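\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\title[Werner measure from rotation invariance]{Werner measure and $\text{SLE}_{8/3}$ from rotation invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the scaling limit of planar self-avoiding walks and polygons exists and is invariant under rotations, then it is conformally invariant. The polygons then converge to Werner measure and the walks to chordal $\text{SLE}_{8/3}$. Lawler, Schramm and Werner identified the limit under the assumption of conformal invariance. We deduce that assumption from a convexity inequality in the pre-Schwarzian derivative, and show that this inequality characterizes Werner measure among loop measures invariant under similarities.
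\end{abstract}

\maketitle

\section{Introduction}

In \cite{LSWsaw}, Lawler, Schramm and Werner showed that the scaling limit of the planar self-avoiding walk has to be $\text{SLE}_{8/3}$, provided two things are true:
\begin{itemize}
\item {\em (Existence)} The critical lattice measures converge, as the mesh tends to zero, to measures on simple curves.
\item {\em (Conformal invariance)} The limit is invariant under all conformal maps.
\end{itemize}
Under the same assumptions, self-avoiding polygons converge to the loop measure constructed by Werner \cite{Werner} and again by Bauer \cite{Bauer}. Following Bauer, we call it {\em Werner measure}. Its appearance as the limit of polygons is the conjecture with which the introduction of \cite{Bauer} ends.

Existence gives invariance under translations and dilations for free. Conformal invariance asks for an infinite-dimensional symmetry of which the lattice shows no trace. In this paper we prove that it can be replaced by
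\begin{itemize}
\item {\em (Rotation invariance)} The limit is invariant under $z\mapsto e^{i\theta}z$.
\end{itemize}
This is Theorem \ref{T:main}. It holds on the square lattice as well as on the hexagonal and triangular lattices. We do not prove existence or rotation invariance. We understand existence in the strong sense customary for $\text{SLE}$, in which rough approximating domains are allowed, and we include convergence of ratios of partition functions. We assume no rate of convergence, no crossing estimate and no value of an exponent.

The idea is as follows. The weight of a polygon is the product of the weights of its parts. One can therefore try to imitate a conformal map $f$ by cutting a loop into small pieces and moving each piece by a similarity tangent to $f$. The logarithm of the resulting density has a first order term, which is linear in $f''/f'$, and a second order term, which disappears because the loop has zero area. We have no estimate for the first order term. Its linearity alone, however, makes the mass of $f(E)$ a convex function of $f''/f'$, for any set $E$ of loops. For $f(z)=1/(z-p)$ this mass is thus subharmonic in $p$, and an exact averaging identity leaves no room for strict subharmonicity.

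In Section \ref{S:P} we state the hypotheses and the theorem. In Section \ref{S:C} we show that the product structure of the lattice weights survives in the limit, see Proposition \ref{P:glue}.

Pieces which nearly touch have to be moved together. We show in Section \ref{S:R} that the places where this happens do not percolate, see Proposition \ref{P:reg}.

In Section \ref{S:I} we move the pieces and obtain the convexity inequality, Theorem \ref{T:convex}. In Section \ref{S:W} we prove that Werner measure is the only similarity-invariant loop measure satisfying it, see Theorem \ref{T:rigid}, and then identify the limit of the walks.

\subsection{Further motivation}

Much of the program around \cite{Bauer} has been completed. The loop measures conjectured by Kontsevich and Suhov exist \cite{Zhan} and are unique \cite{BJ}, and Cardy's formula for the Werner mass of an annulus is proved \cite{ARS}. For self-avoiding walks themselves, the connective constant \cite{DS} and, according to the recent preprint \cite{OAI}, the diameter exponent $3/4$ are known on the hexagonal lattice, and convergence to $\text{SLE}_{8/3}$ is known on random quadrangulations \cite{GM}. To our knowledge, conformal invariance of the walk on a fixed lattice has not been derived from any weaker symmetry. Rotation invariance is a natural intermediate goal. It was obtained for random-cluster models from the Yang--Baxter equation \cite{DKKMO}, and that equation is also available for the hexagonal walk \cite{GlM}.

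In physics, the principle that scale and rotation invariance imply conformal invariance in two dimensions is due to Zamolodchikov \cite{Zam} and Polchinski \cite{Pol}. Their argument needs reflection positivity, without which the principle can fail \cite{RC}, so it does not cover the self-avoiding walk. The first order term above plays the role of the virial current in that discussion.

Some of our tools are borrowed. Cancelling first order terms by averaging over deformations is Pfister's approach to the Mermin--Wagner theorem \cite{Pf}. Freezing the rough part of an interaction on a subcritical set goes back to Ioffe, Shlosman and Velenik \cite{ISV}, and hard cores were treated by Richthammer \cite{Ri}. Section \ref{S:R} builds on the unforced crossings and the index of an annulus of Kemppainen and Smirnov \cite{KS}. We need joint estimates for many annuli, so we give the proofs.

\section{Preliminaries}\label{S:P}

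Curves are oriented, are taken up to increasing reparametrization, and carry the uniform metric. {\em Arcs} and {\em loops} are always simple. We write $B(z,R)$ for an open disk, $\mathbb U=B(0,1)$, and $\mathcal L_R$ for the set of loops in $B(0,R)$ of diameter greater than $1/R$. A {\em similarity} is a map $z\mapsto\lambda z+c$ with $\lambda\in\mathbb C\setminus\{0\}$.

A {\em marked domain} is a simply connected domain $D\subsetneq\mathbb C$ with finitely many distinct prime ends. Marked domains $D_n$ {\em converge} to $D$ if there are conformal maps $\varphi_n:\mathbb U\to D_n$ converging locally uniformly to a conformal map $\varphi:\mathbb U\to D$, such that the preimages of the marked points converge. A {\em chord} of $(D,a,b)$ is the $\varphi$-image of an arc from $\varphi^{-1}(a)$ to $\varphi^{-1}(b)$ which otherwise lies in $\mathbb U$. The topology on chords is that of these preimages.

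Let $\mathbb L$ be the square, hexagonal or triangular lattice, and $x_c$ the reciprocal of its connective constant. A path with $k$ edges has weight $x_c^k$. These weights define a measure $\mu_\delta$ on the oriented self-avoiding polygons of $\delta\mathbb L$. A {\em lattice domain} is a bounded marked domain whose boundary consists of edges of $\delta\mathbb L$ and whose marked points are located at vertices. We denote by $Z_D(a,b)$ the total weight of the lattice paths which are chords of $(D,a,b)$. When it is positive, dividing the weights by it defines the self-avoiding walk in $(D,a,b)$.

We say that {\em the scaling limit exists} if the following hold. In (H2) and (H3) the mesh tends to zero, and the partition functions involved are assumed to be nonzero.
\begin{itemize}
\item[(H1)] There is a nonzero measure $\mu$ on loops, finite on each $\mathcal L_R$, such that $\mu_\delta(F)\to\mu(F)$ as $\delta\to0$ for every bounded continuous $F$ supported in some $\mathcal L_R$.
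\item[(H2)] For each $(D,a,b)$ there is a probability measure $P_{D,a,b}$ of full support on its chords, with the following property. If lattice domains $(D_n,a_n,b_n)$ converge to $(D,a,b)$ and $\gamma_n$ is the self-avoiding walk in $D_n$, then $\varphi_n^{-1}(\gamma_n)$ converges in law to $\varphi^{-1}(\gamma)$, where $\gamma$ has law $P_{D,a,b}$.
\item[(H3)] If lattice domains with four marked points, in any order, converge to $(D,a,b,c,d)$, then
\[
\frac{Z_{D_n}(a_n,b_n)\,Z_{D_n}(c_n,d_n)}{Z_{D_n}(a_n,c_n)\,Z_{D_n}(b_n,d_n)}\longrightarrow\chi(D,a,b,c,d)\in(0,\infty).
\]
\end{itemize}
Hypothesis (H3) expresses convergence of the partition functions in a form from which the lattice factors at the endpoints cancel.

\begin{theorem}\label{T:main}
Suppose that the scaling limit exists and that $\mu$, $P$ and $\chi$ are invariant under rotations. Then $\mu$, with orientations forgotten, is a multiple of Werner measure, and $P_{D,a,b}$ is chordal $\text{SLE}_{8/3}$ for every $(D,a,b)$.
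\end{theorem}

We assume these hypotheses from now on. Since the mesh is arbitrary, $\mu$, $P$ and $\chi$ are invariant under dilations and translations, and hence under all similarities. For $\varphi$ univalent on $\mathbb U$, let $Q_\varphi$ be the pull-back to $\mathbb U$ of the law $P$ in $(\varphi(\mathbb U),\varphi(-1),\varphi(1))$.

\begin{lemma}\label{L:basic}
(i) The map $\varphi\mapsto Q_\varphi$ is weakly continuous and has compact range.

(ii) At any stopping time $s$ before its end, the remainder of a chord $\gamma$ with law $P_{D,a,b}$ has conditional law $P_{D_s,\gamma_s,b}$, where $D_s=D\setminus\gamma[0,s]$.
\end{lemma}

\begin{proof}
Every marked domain is a limit of lattice domains, so continuity follows from (H2) by a diagonal argument. Univalent maps modulo similarities form a compact set. This gives (i).

For (ii), map to the half-plane and stop the lattice walk when its capacity first exceeds a fixed number. The remainder is a self-avoiding walk in the slit lattice domain. Couple the walks so that they converge almost surely. The limit is simple, so the marked slit domains converge, and (H2) gives the claim at fixed times. For a general stopping time, approximate from above by stopping times with countably many values and use (i).
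\end{proof}

We will mostly use domains obtained by removing finitely many disjoint arcs from a Jordan domain $U$ and taking a component. The marked points will be ends of the arcs, or points on their sides, lying in $U$. If the arcs and $\partial U$ converge uniformly, then these marked domains converge. Moreover the maps $\varphi_n$ are equicontinuous at the marked points, because a short crosscut around such a point cuts off a set of small diameter, uniformly in $n$; see \cite[Chapters 1, 2]{Pom}. In this situation the chords in (H2) therefore also converge as curves in the plane.

A lattice marked point may be trapped, that is, not joined by a lattice path to the vertices near $\varphi_n(0)$. By (H2), for large $n$ this happens exactly when its partition functions vanish. Arcs with a trapped end contribute nothing to the sums below, and we discard them. Auxiliary marked points are always approximated by the nearest points which are not trapped.

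\section{Cutting loops into pieces}\label{S:C}

For a closed disk $B$, let $2B$ be the concentric disk of twice the radius. We call $B,B'$ {\em distant} if $2B\cap2B'=\emptyset$. A {\em crossing} from $B$ to $B'$ is an arc which starts in $B$, ends in $B'$, and otherwise avoids both. On the lattice the same definition is applied to vertices.

Suppose the radius of neither disk is a local extreme value, along a loop $\ell$, of the distance to its center. Then the finitely many crossings in $\ell$ are {\em stable}: the crossings of loops or polygons converging to $\ell$ converge to them. A continuous function has only countably many local extreme values. By dilation invariance, for fixed $B,B'$ the crossings of $\mu$-almost every loop are stable.

Consider a Jordan domain $U$ and finitely many disjoint arcs, none contained in $\overline U$. Let one of them, $\xi$, be a crossing which ends at $a\in U\cap\partial B$. Let one of them, $\xi'$, be a crossing which starts at $b\in U\cap\partial B'$. Assume that $a$ and $b$ are adjacent to the same component $D$ of the complement of the arcs in $U$. We call these data a {\em junction}.

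\begin{lemma}\label{L:junction}
There are positive numbers $N_\delta(\xi,B)$ such that, for all lattice approximations of a junction,
\[
\frac{Z_{D_n}(a_n,b_n)}{N_{\delta_n}(\xi_n,B)\,N_{\delta_n}(\xi_n',B')}\longrightarrow\zeta\in(0,\infty).
\]
The limit $\zeta$ is a continuous, similarity-invariant function of the junction. It depends on the arcs only through their parts in $U\cup2B\cup2B'$.
\end{lemma}

\begin{proof}
In a lattice domain with marked points $a,c,c'$, put
\[
N_D(a)=\left(\frac{Z_D(a,c)Z_D(a,c')}{Z_D(c,c')}\right)^{1/2}.
\]
Define $N_\delta(\xi,B)=N_{D'}(a)$, where $D'$ is the lattice version of the component of $\operatorname{int}(2B)\setminus\xi$ adjacent to $a$. For $c,c'$ take the two sides of that point of $\xi$ for which the subarc joining it to $a$ has logarithmic capacity one tenth of the radius of $B$. This choice is continuous and commutes with similarities.

Changing $c,c'$ multiplies $N_D(a)^2$ by a product of ratios of the form in (H3). The square of $Z_D(a,b)/(N_D(a)N_D(b))$ is also such a product. It therefore suffices to prove that $N_D(a)/N_{D'}(a)$ converges. The domains $D,D'$ agree near $a$, and we may take $c,c'$ on $\xi$ as close to $a$ as we like. Let $u,v$ be two of the points $a,c,c'$, and let $F\ge0$ be a nonzero bounded continuous function supported on chords from $u$ to $v$ in the common part of the domains. On the lattice,
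\begin{equation}\label{E:restr}
Z_D(u,v)\,\mathbb E_{D,u,v}[F]=Z_{D'}(u,v)\,\mathbb E_{D',u,v}[F].
\end{equation}
Both expectations have positive limits by (H2), so $Z_D(u,v)/Z_{D'}(u,v)$ converges. This proves convergence and expresses $\zeta$ through $P$ and $\chi$, whence its invariance. The argument allows the disks to vary with $n$, so continuity follows by a diagonal argument.
\end{proof}

To a junction we attach the finite measure $\nu=\zeta P_{D,a,b}$. If $a,b$ do not lie in $U$ next to a common component, we set $\nu=0$.

\begin{proposition}\label{P:glue}
There are locally finite measures $m_{B,B'}$ on crossings between distant disks, with $S_*m_{B,B'}=m_{SB,SB'}$ for all similarities $S$, such that the following holds. Let $U_1,\dots,U_n$ be Jordan domains with disjoint closures, and let $B_j^+$ and $B_{j+1}^-$ be distant disks, with indices modulo $n$. Sample $\ell$ from $\mu$, and sum over all decompositions $\ell=\omega_1\xi_1\cdots\omega_n\xi_n$ in which $\omega_j\subset U_j$, and $\xi_j$ is a crossing from $B_j^+$ to $B_{j+1}^-$ contained in no $\overline U_i$. The resulting measure is
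\begin{equation}\label{E:glue}
1\{\xi_1,\dots,\xi_n\text{ are disjoint}\}\prod_j m_{B_j^+,B_{j+1}^-}(d\xi_j)\prod_j\nu_j(d\omega_j),
\end{equation}
where $\nu_j$ belongs to the junction of $\xi_{j-1}$ and $\xi_j$ in $U_j\setminus\bigcup_i\xi_i$.
\end{proposition}

\begin{proof}
Give a lattice crossing $\xi$ from $B$ to $B'$ the mass
\[
m^\delta(\xi)=x_c^{|\xi|}N_\delta(\xi,B)N_\delta(\xi,B'),
\]
and let $\nu_j^\delta$ be the weight of $\omega_j$ divided by the two factors $N_\delta$ at its ends. Then \eqref{E:glue} is an identity on the lattice. Test it against a bounded continuous function supported near a given decomposition. By (H1) and stability, the polygon side converges. By Lemma \ref{L:junction} and (H2), $\nu_j^\delta\to\nu_j$ along every convergent sequence of crossings.

Take first $n=1$. Any crossing $\xi$ can be completed to a loop by an arc $\omega$, and we let $U$ be a thin neighborhood of $\omega$. For a bump function $F$ around $\omega$, the limit of $\nu^\delta(F)$ is a positive continuous function of the crossing near $\xi$. Dividing by it, we see that $m^\delta$ converges weakly near $\xi$. The limit $m$ is determined by $\mu$ and $\nu$, so it is covariant. We can now pass to the limit for every $n$.
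\end{proof}

\begin{remark}\label{R:gibbs}
For $n=1$ we obtain: given $\xi$ and the event $\omega\subset U$, the law of $\omega$ is $P_{D,a,b}$. This statement involves no normalization. Its proof applies equally to crossings between conformal images of disks, provided these are almost everywhere stable.
\end{remark}

\section{Regularity}\label{S:R}

In this section $\gamma$ has law $P_{D,a,b}$, where $D$ is a slit domain as in a junction. Constants do not depend on $(D,a,b)$. A side of a crosscut is a {\em dead end} if its open arc of prime ends contains neither $a$ nor $b$. Given a locally Lipschitz function $u$ on $D$, call a point {\em $u$-deep} if it lies in a dead end on whose crosscut $u=0$, and is joined to $\partial D$ by a path on which $u=1$.

\begin{lemma}\label{L:dead}
(i) The probability that $\gamma$ contains a $u$-deep point is at most $C\int_D|\nabla u|^2$.

(ii) Fix $R\le1$. Consider the points $x\in B(0,100)$ such that $a,b\notin\overline{B(x,R)}$ and no crosscut contained in $\partial B(x,R)$ separates $a$ from $b$. The probability that $B(x,\epsilon)$ meets both $\gamma$ and $\partial D$ for some such $x$ tends to zero with $\epsilon$, uniformly in $(D,a,b)$.
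\end{lemma}

\begin{proof}
Map $(D,a,b)$ to the strip $\mathbb S=\mathbb R\times(0,1)$ with its two ends. By the compactness in Lemma \ref{L:basic}, the probability of coming within distance $t$ of a given unit segment of $\partial\mathbb S$ tends to zero with $t$, uniformly. Furthermore, for some $\Delta>0$,
\begin{equation}\label{E:bdry}
P(\dist(\gamma,x)\le t)\le Ct^\Delta,\qquad x\in\partial\mathbb S.
\end{equation}
To see this, work in the half-plane, stop $\gamma$ when it reaches distance $t$ from $x$, and map out the slit, sending the tip to $0$. The map extends by reflection to $B(x,t)$. By Koebe's theorems it sends $B(x,t/K)$ into a disk $B(x',C|x'|/K)$ with $x'$ real. For large $K$ this disk is hit with conditional probability at most $1/2$. Iteration gives \eqref{E:bdry}.

A {\em box of generation $n\ge0$} is a dyadic square $T\subset\overline{\mathbb S}$ of side $2^{-n}$ with one side on $\partial\mathbb S$. Let $T^*$ be the part in $\mathbb S$ of its concentric dilation by the factor $5$. For a finite measure $e$ of mass $|e|$, call $T$ {\em heavy} if $e(T^*)\ge c_0(n+1)^{-4}$, where $c_0$ is a small constant. There are at most $C|e|(n+1)^4$ heavy boxes of generation $n$. By \eqref{E:bdry},
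\begin{equation}\label{E:heavy}
P(\gamma\text{ meets a heavy box of generation}\ge n)\le C|e|\,2^{-\Delta n/2}.
\end{equation}

We claim that if $|\nabla u|^2\,d^2w\le e$, then every $u$-deep point $y$ lies in a heavy box. Say the dead end abuts the lower boundary. Let $T_0\supset\dots\supset T_k$ be the boxes on that boundary which contain $y$. Then $T_k^*$ contains a continuum of diameter at least $2^{-k-1}$ on which $u=1$. The vertical segment above $y$ meets the crosscut. So for some $i\le k$, the set $T_i^*$ contains a continuum of diameter at least $2^{-i-1}$ on which $u=0$. By the Poincar\'e inequality, the averages of $u$ over $T_k^*$ and $T_i^*$ are within $Ce(T_k^*)^{1/2}$ of $1$ and within $Ce(T_i^*)^{1/2}$ of $0$, respectively. The averages over $T_n^*$ and $T_{n+1}^*$ differ by at most $Ce(T_n^*)^{1/2}$. Thus $1\le C\sum_n e(T_n^*)^{1/2}$, which proves the claim. Together with \eqref{E:heavy} it gives (i).

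For (ii), let $y\in D\cap B(x,\epsilon)$. It lies in a dead end bounded by an arc of $\partial B(x,R)$. So it is deep for the function which is $1$ on $B(x,R/2)$, is $0$ outside $B(x,R)$, and is linear in $|w-x|$ in between. One measure $e$, of mass $CR^{-2}$, dominates the energy of all these functions. Hence $y$ lies in a heavy box for $e$. The point $y$ is also deep for the truncation of $\log(R/|w-x|)/\log(R/\epsilon)$ to $[0,1]$, whose energy tends to zero with $\epsilon$. By the claim, the distance from $y$ to $\partial\mathbb S$ tends to zero as well. Now \eqref{E:heavy} disposes of the $e$-heavy boxes of large generation. The others are bounded in number, and the first observation of the proof applies to each of them.
\end{proof}

Given $M>1$, a {\em visit} to $B(z,\rho)$ is a time interval which begins when $\gamma$ hits $\overline{B(z,\rho)}$ and ends when it next leaves $B(z,M\rho)$. Let $V(z,\rho)$ be the number of successive visits. {\em Sessions} for a disk are successive stopping time intervals $[\sigma_i,\tau_i]$ such that $\gamma$ is in the open disk only during the intervals $(\sigma_i,\tau_i)$. The next lemma bounds the number of visits by quantities which are decided during the sessions.

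\begin{lemma}\label{L:visits}
There is a constant $M\ge2$ with the following property. If $\overline{B(z,\rho)}\subset D$ and $[\sigma_i,\tau_i]$ are sessions for this disk, then
\[
V(z,\rho/M)\le34+2\sum_iG_i,
\]
where $G_i\ge0$ is known at time $\tau_i$ and $\mathbb E[e^{10G_i}\mid\gamma[0,\sigma_i]]\le2$.
\end{lemma}

\begin{proof}
Write $M=e^{17m}$. Let $h(w)$ be $-\frac12+\frac1m\log(\rho/|w-z|)$, truncated to $[-\frac12,\frac{33}2]$. We divide each session into stages, each starting at a time $s$ with $h(\gamma_s)\in\mathbb Z+\frac12$.

The {\em gates} of a stage are the components in $D_s$ of the $17$ circles $\{h=0\},\dots,\{h=16\}$. They cut $D_s$ into {\em chambers}, which form a tree. The side of a gate not containing $b$ is {\em behind} it. A {\em retreat} occurs when $\gamma$, having hit a gate $c$, is later at a point behind $c$ where $|h-h(c)|=1$. An {\em incident} is either a hit of a gate which is a full circle, or else a retreat. After the first incident we wait until $h$ has changed by $\frac12$, and start a new stage. A stage also ends when its session ends. There are at most $17$ incidents at full circles altogether. Let $G_i$ count the other incidents in session $i$.

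Suppose the incident of a stage is a retreat, and follow the tree from $c$ to the current point. We find a chamber $O$ between consecutive circles such that $\gamma$ has hit the gate $c(O)$ leading from $O$ towards $b$, and afterwards a gate of $O$ on the other circle. Fix $O$, and stop $\gamma$ when it first hits $c(O)$. This gate now consists of two crosscuts issuing from the tip, so everything behind it lies in their dead ends. Put $u=|h-h(c(O))|$ on $O$, and extend $u$ continuously by constants. Points on the gates of $O$ on the other circle are $u$-deep. The energies of these functions add up to at most $32\pi/m$. By Lemma \ref{L:dead}(i), a stage has a retreat as its incident with conditional probability at most $C/m$. For large $m$ this gives the bound on $G_i$.

It remains to count. Let $I(t)$ be the least number of crossings of the annulus $\{5\le h\le11\}$ made by a path from $\gamma_t$ to $b$ in $D_t$. Then $I(0)=0$. We can always reach $b$ from $\gamma_t$ by running backwards alongside $\gamma$, up to the last point at which a given earlier path to $b$ meets $\gamma[0,t]$, and then following that path. In particular $I$ does not increase between sessions.

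Consider a stage $[s,t]$. Let $c_1,\dots,c_k$ be the gates separating $\gamma_s$ from $b$, in order. Put $h_0=h(\gamma_s)$, $h_i=h(c_i)$ and $h_{k+1}=-\frac12$. Then $I(s)$ is the number of crossings of $[5,11]$ by the sequence $(h_i)$. Let $i(v)$ be the largest index of a gate $c_i$ hit by time $v$ and no later than the incident, or $0$ if there is none. Until the incident, $\gamma_v$ is in the chamber between $c_{i(v)}$ and $c_{i(v)+1}$, or is behind one of its gates by less than one unit of $h$. Hence
\begin{equation}\label{E:follow}
|h(\gamma_v)-h_{i(v)}|\le\tfrac52,\qquad s\le v\le t.
\end{equation}
Each crossing of the whole annulus $\{\rho/M\le|w-z|\le\rho\}$ during the stage therefore uses up a crossing of $[5,11]$ by $(h_0,\dots,h_{i(t)})$.

To bound $I(t)$, run back from $\gamma_t$ to an optimal path which starts where $c_{i(t)}$ was first hit, or at $\gamma_s$ if $i(t)=0$. By \eqref{E:follow} this adds at most one crossing to those of $(h_{i(t)},\dots,h_{k+1})$. It adds none if $h(\gamma_t)=-\frac12$, which is the case at the end of a session. So the number of crossings of the whole annulus in the stage is at most $I(s)-I(t)$, plus one if there is an incident. For each incident, at most one further crossing straddles the end of a stage. Summing over the stages proves the lemma.
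\end{proof}

We fix this $M$. Let $\psi:(0,\infty)\to(0,\infty]$ be nondecreasing with $\psi(0+)=0$. A curve is {\em $\psi$-regular at $(z,L)$} if any two of its points in $B(z,50L)$ at distance at most $tL$ are joined by a subarc of diameter at most $\psi(t)L$.

This is a compactness condition. A regular curve has boundedly many disjoint subarcs of a given diameter in $B(z,50L)$. Hence, for a sequence of curves which are $\psi$-regular at $(0,1)$, the parts relevant to $B(0,30)$ converge along a subsequence to finitely many disjoint arcs.

\begin{proposition}\label{P:reg}
There are $C,c,\theta>0$, and for each large $n$ a function $\psi$, with the following property. Let $z_0\in L\mathbb Z^2$ and $B(z_0,d)\subset D$. Let $X_z$, $z\in L\mathbb Z^2$, be events which, given $\gamma$, have probability at most $e^{-n}$, and are mutually independent for points more than $100L$ apart. Call $z$ {\em bad} if $X_z$ occurs or $\gamma$ is not $\psi$-regular at $(z,L)$. Then:

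(i) $P(z_0\text{ is bad})\le Ce^{-n}$ if $L/d$ is small.

(ii) For $K\le d/(4L)$, the probability that a chain of bad points with steps at most $50L$ joins $B(z_0,50L)$ to the complement of $B(z_0,KL)$ is at most $Ce^{-cK^\theta}$.
\end{proposition}

\begin{proof}
By scaling let $L=1$. We may assume that $d$ is large. Put $\rho_j=100M^j$.

We first construct $\psi$. Fix $z$, and use the first $n$ visits to $B(z,\rho_0)$ as sessions. Let $B'=B(x',\rho')$ range over the disks in $B(z,99)$ with rational center and radius. A session {\em fails} in either of two cases.

The first case is that for some $B'$ its variable $G$ from Lemma \ref{L:visits} exceeds a threshold depending on $B'$. If $V(z,\rho_0)\le n$ and this does not happen, then $V(x',\rho'/M)$ is at most some number $n(B')$. The {\em observation times} for $B'$ are the starts of the sessions and the ends of the first $n(B')$ visits to $B(x',\rho'/M)$. The second case is that, between an observation time $s$ and the end of the same session, the event of Lemma \ref{L:dead}(ii), centered at $z$, occurs in $D_s$ with $R=2^{-l}$ and $\epsilon=\epsilon(B',l)$, for some $B'$ and $l$. We choose the thresholds and the numbers $\epsilon(B',l)$ so that each session fails with conditional probability at most $p=(2e)^{-n}$.

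We claim that the curves with $V(z,\rho_0)\le n$ and no failed session are $\psi$-regular at $(z,1)$ for a common $\psi$. Otherwise there is a sequence of such curves with pairs of points converging to some $x\in\overline{B(z,50)}$, while the subarcs between them have diameter bounded below. Choose a small $B'$ with $x\in B(x',\rho'/M)$. The two points belong to different visits to $B(x',\rho'/M)$. Pass to a subsequence along which the distance from $x$ to the $i$th visit converges for every $i$. Let $i_1<i_2$ be the first two indices with limit zero. Choose $R=2^{-l}$ so that $\overline{B(x,R)}$ lies in $B(x',\rho'/M)$ and eventually misses all other visits before $i_2$. Let $s$ be the last observation time before visit $i_2$.

A crosscut of $D_s$ on $\partial B(x,R)$ has both ends on visit $i_1$. Together with a subarc of that visit it forms a Jordan curve in $B'$. Neither $\gamma_s$ nor $b$ lies in $B'$, so the crosscut does not separate them. Both visits eventually enter $B(x,\epsilon(B',l))$, so the session fails. This contradiction proves the claim.

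Let $j_*$ be maximal with $\rho_{j_*+1}\le d/2$. For $j<j_*$, say that $z$ has a {\em fault of order $j$} if
\[
V(z,\rho_j)>n2^j\quad\text{and}\quad V(z,\rho_{j+1})\le n2^{j+1}.
\]
We also count as faults of order $0$ the event $X_z$, and the failure of one of the $n$ sessions above. To a fault of order $j$ we attach the disk $\overline{B(z,\rho_{j+2})}$. For prescribed faults of orders $j_1,\dots,j_k$ with disjoint disks,
\begin{equation}\label{E:faults}
P(\text{all of them occur})\le\prod_i\exp(-n2^{j_i}).
\end{equation}
Indeed, for a fault of the first kind, use the visits to $B(z,\rho_{j+1})$ as sessions in Lemma \ref{L:visits}, and assign the factor $e^{10G}/2$ to each of the first $n2^{j+1}$ of them. If the fault occurs and $n\ge100$, the product of these factors is at least $\exp(n2^j)$. For a failure, assign $(1+p^{-1}1\{\text{fails}\})/2$ to each of the $n$ sessions. If the fault occurs, the product is at least $e^n$. Sessions belonging to disjoint disks are disjoint in time, and every factor has conditional mean at most one at the start of its session. The product of all factors therefore has mean at most one. The events $X_z$ are handled by conditioning on $\gamma$. This proves \eqref{E:faults}.

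Put $\theta=\log2/\log M$. By Lemma \ref{L:visits} with a single session,
\[
P(V(z,\rho_{j_*})>n2^{j_*})\le\exp(-n2^{j_*}),\qquad 2^{j_*}\ge cd^\theta.
\]
Outside this event a bad point has a fault: take the largest $j\le j_*$ with $V(z,\rho_j)>n2^j$, or use the claim if there is none. This gives (i).

For (ii), apply the Vitali covering lemma to the disks of the faults along the chain. We obtain a sequence of faults with disjoint disks, starting near $z_0$, such that the fourfold dilations of consecutive disks meet and $\sum_iM^{j_i}\ge cK$. In particular $\sum_i2^{j_i}\ge(cK)^\theta$. Given the orders, there are at most $CM^{2(j_{i-1}+j_i)}$ choices for the $i$th fault once the previous one is known. For large $n$ we have $\sum_jCM^{4j}\exp(-n2^{j-1})\le1/2$. Summing \eqref{E:faults} over all such sequences gives (ii).
\end{proof}

\begin{remark}\label{R:loops}
These bounds hold, with other constants, for $\mu$ restricted to a small neighborhood $E_0$ of any loop $\ell_0$. To see this, choose a short stable crossing in $\ell_0$ and a thin Jordan domain around the rest of $\ell_0$. By Proposition \ref{P:glue}, the restriction of $\mu$ to $E_0$ is dominated by a finite mixture of laws $P_{D,a,b}$. Do this at two different places on $\ell_0$. For some $d>0$, every point near $\ell_0$ is at distance at least $d$ from $\partial D$ in one of the two mixtures.

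It follows that $\mu$-almost every loop has zero area. By compactness, a $\psi$-regular curve misses a disk of radius $c(\psi)L$ in the square of side $L$ centered at $z$. So for small $L$ the square containing a given density point of $\ell$ has a bad center. By (i) and Fatou's lemma, the integral of the area over $E_0$ is at most $Ce^{-n}$, for every large $n$.
\end{remark}

\section{A convexity inequality}\label{S:I}

We write $A_f=f''/f'$ for the pre-Schwarzian derivative.

\begin{theorem}\label{T:convex}
Let $f_0$ be univalent on a domain $\Omega$. Let $\pi$ be a probability measure on a compact family of univalent maps on $\Omega$ such that $\int A_f\,\pi(df)=A_{f_0}$. Then for every Borel set $E$ of loops in $\Omega$,
\begin{equation}\label{E:convex}
\sqrt{\mu(f_0E)}\le\int\sqrt{\mu(fE)}\ \pi(df).
\end{equation}
\end{theorem}

The proof occupies this section. Composing with $f_0^{-1}$, we may assume that $f_0$ is the identity. By Minkowski's inequality, \eqref{E:convex} passes to countable disjoint unions. So we may assume that $E$ is compact and lies in a neighborhood $E_0$ as in Remark \ref{R:loops}. Fix a compact set $\Omega_0\subset\Omega$ whose interior contains all loops of $E$.

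\subsection{Hinges}
Let $L>0$, $r=\alpha L$ and $r'=\beta L$. The constants $\epsilon\ll\alpha\ll\beta\ll1$, with $1/\alpha$ an integer, are chosen in Lemma \ref{L:local}. Afterwards $L$ tends to zero. The points $j\in r\mathbb Z^2\cap\Omega_0$ are called {\em sites}. Each site carries independent random variables: $s_j$ uniform on $[r,2r]$, $t_j$ uniform on $[3r,4r]$, and $y_j^-,y_j^+\in\mathbb C^2$ with density
\[
q(y)=\text{const}\cdot(1-|y|^2)_+^{10}.
\]
For a map $f$, in the family or equal to the identity, we define two similarities, the {\em frames} at $j$, by
\begin{equation}\label{E:frame}
g_j^\pm(w)=f(j)+f'(j)\left(e^{\epsilon y_1}w+\epsilon Ly_2\right),\qquad (y_1,y_2)=y_j^\pm.
\end{equation}
They determine the disks
\[
C_j=g_j^-\big(\overline{B(0,s_j)}\big),\qquad B_j^\pm=g_j^\pm\big(\overline{B(0,t_j)}\big),\qquad U_j=g_j^-(B(0,r')).
\]
The disks $C_j$ cover the loops under consideration, and $C_j$ lies in the interior of both $B_j^-$ and $B_j^+$.

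Given a loop $\ell$, let $\Sigma$ be the set of sites $j$ for which $\ell$ meets $C_j$. By a fixed rule, choose a maximal $10r'$-separated subset $H$ of $\Sigma$. Call $j\in H$ a {\em hinge} if some subarc of $\ell$ in $U_j$ contains $\ell\cap(B_j^-\cup B_j^+)$. The part $\omega_j$ of this subarc from its first point in $B_j^-$ to its last point in $B_j^+$ is the {\em connector} at $j$. Suppose there are at least two hinges. Removing the connectors leaves the {\em pieces}, each of which is a crossing from some $B_j^+$ to some $B_k^-$. The {\em skeleton} consists of $\Sigma$, the hinges in their cyclic order, the variables at all sites, and the pieces.

By Proposition \ref{P:glue}, if $\ell$ is sampled from $\mu$, the skeleton has the measure
\begin{equation}\label{E:skeleton}
W\cdot1\{\text{the pieces are disjoint}\}\prod_{\text{pieces}}m(d\xi)\prod_{\text{frames}}q(y)\,dy\prod_{\text{sites}}\frac{ds_j\,dt_j}{r^2}.
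\end{equation}
Here $W$ is the $\prod_j\nu_j$-mass of the connectors for which the assembled loop has the given skeleton.

The weight $W$ is a product of local factors. A site $k$ farther than $3r'$ from $H$ contributes the indicator that the pieces meet $C_k$ exactly when $k\in\Sigma$. A site $j\in H$ which is not a hinge contributes these indicators for $|k-j|\le3r'$, and the indicator that the hinge condition fails at $j$. A hinge $j$ contributes the $\nu_j$-mass of the arcs $\omega$ which, together with the pieces, give the prescribed $\Sigma$ within distance $3r'$ of $j$ and make $j$ a hinge with connector $\omega$.

For $z\in L\mathbb Z^2$, let $W_z$ be the product of the factors of the sites in the half-open square of side $L$ centered at $z$. Then $W=\prod_zW_z$. As a function of the frames and pieces, $W_z$ is the same for every $f$, and it is unchanged when one similarity is applied to all of them.

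\subsection{Freezing}
Now let $f$ be the identity. An {\em object} is either a piece together with the frames $g_j^+,g_k^-$ at its ends, or one of the remaining frames. A piece $\xi$ is {\em long} if $\diam(g_j^+)^{-1}(\xi)>L$. The sites of an object are those of its frames and, for a long piece, also all $i$ such that the piece meets $C_i$.

We define a number $w_z\in[0,W_z]$. If a site of a long piece lies within $10L$ of $z$, put $w_z=0$. Otherwise $W_z$ depends only on the objects with a site within $5L$ of $z$. Call a move of these objects {\em admissible} if each is moved by its own similarity and all their new frames have $|y|\le2$ in \eqref{E:frame}. Let $w_z$ be the infimum of $W_z$ over the admissible moves, where a move which makes two pieces meet is given the value $0$. This is a universally measurable function. It depends on the objects only through their classes modulo similarities.

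Given the skeleton, {\em freeze} the points $z$ independently with probability $1-w_z/W_z$. The joint measure of the skeleton and the frozen set $\mathcal F$ is \eqref{E:skeleton} with $W$ replaced by
\begin{equation}\label{E:frozen}
\prod_{z\in\mathcal F}(W_z-w_z)\prod_{z\notin\mathcal F}w_z.
\end{equation}
Points farther than $11L$ from $\ell$ have $W_z=w_z=1$ and are never frozen.

\begin{lemma}\label{L:local}
Given $\psi$ and $p>0$, we can choose $\beta,\alpha,\epsilon$ so that the following holds for all small $L$. If $\ell\in E$ is $\psi$-regular at $(z,L)$, then $w_z\ge(1-p)W_z$ outside an event of probability at most $p$, which depends only on $\ell$ and the variables at the sites in $B(z,40L)$.
\end{lemma}

\begin{proof}
Rescale so that $L=1$ and $z=0$. Choose $\beta$ with $\psi(12\beta)<1/10$, and then $\alpha\ll\beta$ with $\psi(10\alpha)<\beta/4$. For $j\in H\cap B(0,30)$, the set $\ell\cap B(j,5r)$ lies on a subarc in $B(j,r'/2)$, so $j$ is a hinge. By maximality of $H$, every point of $\ell\cap B(0,20)$ is within $12r'$ of a connector, and so is joined to it by a subarc of diameter less than $1/10$. Hence no long piece meets $B(0,15)$.

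There are boundedly many possibilities for $H\cap B(0,30)$. We take for the exceptional event that $w_0<(1-p)W_0$ for at least one possibility compatible with $\Sigma\cap B(0,40)$. Suppose its probability exceeds $p$ along a sequence of regular loops $\ell_n$, with $\epsilon_n\to0$. We may assume that the loops converge near $B(0,30)$ to finitely many disjoint arcs. Admissible moves converge to the identity, uniformly in the frames.

For almost all radii $t_j$, the crossings of the limiting arcs are stable. The pieces and connectors near $0$ then converge, also after any admissible moves, and the limiting pieces are disjoint. By Lemmas \ref{L:basic} and \ref{L:junction}, each $\nu_j$ converges weakly to the measure $\nu_j^\infty$ of the limiting junction.

Fix such radii $t_j$. For almost all radii $s_k$, the number $s_k$ differs from the distance from $k$ to each limiting piece and connector, and is not an atom of $\dist(k,\omega)$ under any $\nu_j^\infty$. The hinge conditions hold with room to spare. Thus the indicator factors in $W_0$ are eventually equal to one. The factor of a hinge converges to the $\nu_j^\infty$-measure of a set with null boundary. That set contains a neighborhood of the limiting connector, so its measure is positive by (H2).

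So $W_0$ has the same positive limit along all sequences of frames and admissible moves. For almost all radii, $w_0/W_0\to1$ uniformly in the frames. This contradicts the choice of $\ell_n$.
\end{proof}

Take $n$ and $\psi$ from Proposition \ref{P:reg}, and apply the lemma with $p=e^{-n}/2$. Realize the freezing by independent uniform variables, one for each $z$. Let $X_z$ be the event that the exceptional event occurs or the uniform variable at $z$ exceeds $1-p$. Then every frozen point is bad.

Tie two objects together if both have a site within $10L$ of the same frozen point. The classes generated by these ties are the {\em clusters}. For a frame, let $R$ be $L$ plus the diameter of the set of sites of its cluster. The frozen points involved in a cluster are connected by steps of length at most $30L$. By Remark \ref{R:loops}, the variables $\min(R,L^{9/10})/L$ have moments of all orders, bounded uniformly in the frame and in $L$.

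Let $\mathcal G$ be the event that $\ell\in E$, that there are at least two hinges, and that all frames satisfy
\[
R\le L^{9/10},\qquad 1-|y|\ge L^{1/2}.
\]
If there are fewer than two hinges, then by the proof of Lemma \ref{L:local} the loop is irregular all along its length. There are $O(L^{-2})$ frames, and each violates the last condition with probability $O(L^{11/2})$. So Proposition \ref{P:reg} shows that the mass of $\mathcal G$ tends to $\mu(E)$.

Put
\[
\Theta=\sum(1-|y|)^{-2}R^4L^{-2},
\]
where the sum is over the frames whose site is within $30L$ of $\ell$. By H\"older's inequality,
\begin{equation}\label{E:theta}
\int_{\mathcal G}\Theta\le CL^2\sum_j\mu\big(\ell\in E:\dist(j,\ell)\le30L\big)^{1/3}\longrightarrow0,
\end{equation}
because almost every loop has zero area.

\subsection{Moving the clusters}

\begin{proof}[Proof of Theorem \ref{T:convex}]
Work on $\mathcal G$, and let $f$ belong to the family. In each cluster take the lexicographically first site $o$, and move all objects of the cluster by
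\[
S_o(w)=f(o)+f'(o)(w-o).
\]
Keep $\Sigma$, the hinges and the radii. We regard the result as a skeleton for the map $f$. Consider a frame at the site $j$, and put $d=j-o$ and $\lambda=f'(o)/f'(j)$. Its new coordinates in \eqref{E:frame} are
\[
y_1'=y_1+\frac{\log\lambda}{\epsilon},\qquad
y_2'=\lambda y_2+\frac{f(o)+f'(o)d-f(j)}{\epsilon Lf'(j)}.
\]
By Taylor's formula, uniformly in $f$,
\begin{equation}\label{E:taylor}
\begin{aligned}
y'-y&=-A_f(o)\left(\frac d\epsilon,\ d\cdot y_2+\frac{d^2}{2\epsilon L}\right)+O(R^3/L),\\
\log|\lambda|^2&=-2\operatorname{Re}(A_f(o)d)+O(R^2).
\end{aligned}
\end{equation}
In particular $|y'-y|=O(R^2/L)=o(1-|y|)$. Each moved piece is within $O(R^2)=o(r)$ of its image under $f$, so objects which were far apart remain far apart.

We compare the new weights $W_z'$ with the old ones. If $z$ is frozen, all objects near $z$ are moved by one similarity, so $W_z'=W_z$. If $z$ is not frozen, compose the move with the inverse of the similarity tangent to $f$ at $z$. For the objects near $z$ this is an admissible move, so $W_z'\ge w_z>0$. In both cases the pieces near $z$ stay disjoint.

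A long piece is in the same cluster as all frames near it, so it meets the same disks $C_i$ as before. Hence the sites of the objects and the numbers $w_z$ can be read from the new skeleton. For fixed $\mathcal F$ so can the clusters, and the move is injective.

Once $\mathcal F$ and the sites of the objects are fixed, each object is moved by a deterministic similarity. This preserves the measures $m$, and multiplies $dy$ by $|\lambda|^2$. The weight \eqref{E:frozen} is unchanged when $W_z$ is replaced by $W_z'$. For a new skeleton which arises in this way, all $W_z'-w_z$ are nonnegative, and so the sum of these weights over the possible $\mathcal F$ is at most $\prod_zW_z'$. Comparing with \eqref{E:skeleton} for the map $f$, we obtain
\begin{equation}\label{E:compare}
\int_{\mathcal G}J_f\le\mu\big((fE)_L\big),\qquad J_f=\prod_{\text{frames}}|\lambda|^2\frac{q(y')}{q(y)}.
\end{equation}
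Here $(fE)_L$ is the $CL$-neighborhood of $fE$. It contains every loop having one of the new skeletons, since connectors have diameter $O(L)$.

Frames farther than $30L$ from $\ell$ form clusters by themselves and contribute the factor $1$ to $J_f$. For the others use \eqref{E:taylor}, and the fact that the first two derivatives of $\log q$ are $O((1-|y|)^{-2})$. This gives
\[
\log J_f=\sum_{\text{clusters}}\operatorname{Re}\big(A_f(o)\,v_o\big)+O(\Theta),
\]
where the complex numbers $v_o$ do not depend on $f$. The sum vanishes when integrated against $\pi$. By Jensen's inequality, $\int\sqrt{J_f}\,\pi(df)\ge e^{-C\Theta}$. By \eqref{E:compare} and the Cauchy--Schwarz inequality,
\[
\int_{\mathcal G}e^{-C\Theta}\le\sqrt{\mu(E)}\int\sqrt{\mu\big((fE)_L\big)}\ \pi(df).
\]
Let $L\to0$. The left side tends to $\mu(E)$ by \eqref{E:theta}. Since $fE$ is compact, $\mu((fE)_L)$ decreases to $\mu(fE)$, and these masses are bounded uniformly in $f$. This proves \eqref{E:convex}.
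\end{proof}

\section{Conformal invariance}\label{S:W}

We recall Werner's uniqueness theorem \cite[Proposition 3]{Werner}, of which an elementary proof is given in \cite[Section 3]{Bauer}. Let $\mu$ be a nonzero measure on unoriented loops, finite on each $\mathcal L_R$. If every conformal map between simply connected planar domains carries the restriction of $\mu$ to the first domain onto its restriction to the second, then $\mu$ is a multiple of Werner measure.

The next theorem makes no reference to the lattice.

\begin{theorem}\label{T:rigid}
Let $\mu$ be a nonzero similarity-invariant measure on loops, finite on each $\mathcal L_R$, which satisfies the conclusion of Theorem \ref{T:convex}. Then $\mu$ is invariant under conformal maps of simply connected domains. With orientations forgotten, it is a multiple of Werner measure.
\end{theorem}

\begin{proof}
Let $M_p(z)=1/(z-p)$, so that $A_{M_p}(z)=-2/(z-p)$. On the loops having $p$ in their exterior, define $\mu_p(E)=\mu(M_pE)$. We first show that $\mu_p=\mu$ on these loops.

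Let $\Phi_\ell$ map the exterior of $\ell$ conformally onto $\mathbb U$, with $\Phi_\ell(\infty)=0$. Let $\rho_\ell=|\Phi_\ell'|/(1-|\Phi_\ell|^2)$ be the hyperbolic density. For $p$ in the exterior put
\[
k(\ell,p)=\kappa(|\Phi_\ell(p)|)\,\rho_\ell(p)^2,
\]
and put $k=0$ elsewhere. Here $\kappa\ge0$ is continuous, has compact support in $(0,1)$, and is normalized so that $\int k(\ell,p)\,d^2p=1$. The measure $k(\ell,p)\,d^2p$ is an average of equilibrium measures of curves surrounding $\ell$. Their potentials are constant inside, so
\begin{equation}\label{E:mean}
\int A_{M_p}\,k(\ell,p)\,d^2p=0\quad\text{near $\ell$ and in its interior.}
\end{equation}

Let $Y(\ell,p)$ be the density of the absolutely continuous part of $\mu_p(d\ell)\,d^2p$ with respect to $\mu(d\ell)\,d^2p$. We claim that
\begin{equation}\label{E:sub}
\int\sqrt{Y(\ell,p)}\,k(\ell,p)\,d^2p\ge1\quad\text{for $\mu$-almost every }\ell.
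\end{equation}
Fix a Jordan domain $\Omega$ and a continuous probability density $k_0$, compactly supported outside $\overline\Omega$, such that $\int A_{M_p}k_0(p)\,d^2p=0$ on $\Omega$. Apply \eqref{E:convex} to the cells $E_n(\ell)$ of a generating sequence of finite partitions of the loops of $\mathcal L_R$ in $\Omega$. By martingale convergence, $\mu_p(E_n(\ell))/\mu(E_n(\ell))\to Y(\ell,p)$ almost everywhere. The square roots are bounded in $L^2$, so they converge in $L^1$. This gives \eqref{E:sub} with $k_0$ in place of $k(\ell,\cdot)$. Countably many $\Omega$ suffice, and for each of them the densities $k_0$ with support in a given compact set form a separable set in the uniform norm. So for almost every $\ell$ the inequality holds for all $k_0$ at once, and \eqref{E:mean} gives the claim.

Next let $G(\ell)=G_1(o(\ell))G_2(\capa\ell)$. Here $o(\ell)$ is the barycenter of the interior of $\ell$, $\capa$ is logarithmic capacity, and $G_1,G_2\ge0$ are continuous with compact support in $\mathbb C$ and $(0,\infty)$, with $\int G_1=1$. Then $\mu(G)<\infty$. We claim that
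\begin{equation}\label{E:transport}
\iint G(\ell)\,k(\ell,p)\,\mu_p(d\ell)\,d^2p=\mu(G).
\end{equation}
On the right side insert $1=\int k\,d^2p$, translate $p$ to $0$, and integrate out $G_1$. We get
\[
\int G_2(\capa\ell)\,\rho_\ell(0)^2\,\kappa(|\Phi_\ell(0)|)\,\mu(d\ell),
\]
an integral over the loops with $0$ in their exterior. On such loops the inversion $M_0$ interchanges $\capa\ell$ and $\rho_\ell(0)$, and preserves $|\Phi_\ell(0)|$. Since $M_p^{-1}=p+M_0$, the left side of \eqref{E:transport} equals
\[
\int G_2(\rho_\ell(0))\,(\capa\ell)^2\,\kappa(|\Phi_\ell(0)|)\,\mu(d\ell).
\]
Write $\ell=t\ell_1$ with $\capa\ell_1=1$. By dilation invariance, $\mu$ is the product of $dt/t$ and a measure on the loops $\ell_1$. With $s=\rho_{\ell_1}(0)$, the two integrals over $t$ are
\[
\int_0^\infty G_2(t)\,\frac{s^2}{t^2}\,\frac{dt}t\qquad\text{and}\qquad\int_0^\infty G_2(s/t)\,t^2\,\frac{dt}t.
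\]
They are equal, which proves \eqref{E:transport}.

From \eqref{E:sub} and \eqref{E:transport},
\[
\iint\big(\sqrt Y-1\big)^2\,Gk\ \mu(d\ell)\,d^2p\le\mu(G)-2\mu(G)+\mu(G)=0.
\]
Thus $Y=1$ where $Gk>0$, and \eqref{E:transport} leaves no mass there for a singular part. Varying $G$ and $\kappa$, we get $\mu_p=\mu$ for almost every $p$. By translation invariance this holds for every $p$.

Now let $\Omega$ be bounded by an analytic Jordan curve $\Gamma$. Let $f$ be univalent and close to the identity on a fixed neighborhood of $\overline\Omega$. Extend $\log|f'|$ from $\overline\Omega$ to a bounded continuous function which is harmonic outside $\Gamma$. Up to a constant, this function is $-2\int\log|z-p|\,\sigma(dp)$, where $\sigma$ is a signed measure on $\Gamma$ with total mass zero and uniformly small density. Adding the equilibrium measure of $\Gamma$ to $\sigma$ gives a probability measure $\pi$ with
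\[
A_f=\int A_{M_p}\,\pi(dp)\quad\text{on }\Omega.
\]
By \eqref{E:convex}, $\mu(fE)\le\mu(E)$ for sets $E$ of loops in $\Omega$. Applying this also to $f^{-1}$ gives equality for loops in a fixed compact subset of $\Omega$.

Finally, let $\varphi$ be univalent on $\mathbb U$, and let $E$ be a set of loops in $B(0,s)$ with $s<1$. The maps $\varphi_t(z)=(\varphi(tz)-\varphi(0))/t$, $0\le t\le1$, join a similarity to a translate of $\varphi$. By what we have just shown, $t\mapsto\mu(\varphi_tE)$ is locally constant. Hence $\mu(\varphi E)=\mu(E)$, and Werner's theorem applies.
\end{proof}

\begin{remark}
Werner measure satisfies \eqref{E:convex} with equality, so Theorem \ref{T:rigid} is a characterization. Some hypothesis beyond similarity invariance is needed, as the invariant measure on round circles shows.
\end{remark}

\begin{proof}[Proof of Theorem \ref{T:main}]
The statement about $\mu$ follows from Theorems \ref{T:convex} and \ref{T:rigid}. We note that $\mu$ has full support. Indeed, let $\xi$ be a crossing in the support of some $m_{B,B'}$. By Proposition \ref{P:glue} and (H2), every loop containing a similar copy of $\xi$ lies in the support of $\mu$, and such loops are dense.

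Let $f$ be univalent in a neighborhood of $\overline{\mathbb U}$. For small $t$, let $\xi_t$ be the arc which runs along the real axis from $1-t$ to $1+t$, along a semicircle to $-1-t$, and along the real axis to $-1+t$. It is a crossing between two small disks $B,B'$. Apply Remark \ref{R:gibbs} to $(B,B',\mathbb U)$ and to $(fB,fB',f\mathbb U)$. The second application is justified because $f$ preserves $\mu$, so these crossings are also almost everywhere stable. For the same reason, $f$ carries one conditional law to the other:
\[
f_*P_{D,a,b}=P_{fD,fa,fb},
\]
where $(D,a,b)$ is the marked component of $\mathbb U\setminus\xi$, for almost every $\xi$ near $\xi_t$. By full support and continuity this holds for $\xi=\xi_t$. Letting $t\to0$ gives $Q_f=Q_{\mathrm{id}}$. Such maps $f$ are dense among the univalent maps on $\mathbb U$. By Lemma \ref{L:basic}, the family $P$ is conformally invariant.

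Now let $D'\subset\mathbb U$ be simply connected and agree with $\mathbb U$ near $\pm1$. Passing to the limit in \eqref{E:restr} shows that $P_{\mathbb U,-1,1}$, conditioned on the chord staying in $D'$, is $P_{D',-1,1}$. By \cite{LSWrest}, as stated in \cite[Theorem 1]{LSWsaw}, the only conformally invariant family of laws on simple chords with this restriction property is chordal $\text{SLE}_{8/3}$.
\end{proof}

\begin{remark}
The rotations which preserve $\mu$, $P$ and $\chi$ form a closed subgroup of the circle. So in Theorem \ref{T:main} it is enough to assume invariance under a single rotation by an irrational multiple of $\pi$.
\end{remark}

\end{document}
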